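\documentclass[11pt,reqno]{amsproc}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,d}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\epsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Div}{\operatorname{div}}

\title[Renormalized solutions for relativistic Vlasov--Maxwell--Boltzmann]
{Renormalized Solutions for Relativistic\\ Vlasov--Maxwell--Boltzmann with Large Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

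\begin{document}

\begin{abstract}
We prove that the relativistic Vlasov--Maxwell--Boltzmann system with angular
cutoff has global renormalized solutions in $\R^3$ and in $\mathbb T^3$, for any
finite number of species and all data of finite mass, energy, entropy and first
spatial moment. Hard spheres are included. The equation holds with no Young
measure and no defect measure. We also show that strong $L^1$ convergence of the
densities propagates from the initial time, even if the fields converge only
weakly. The proof uses a conservative approximation and uniform bounds on high
amplitude cutoffs. The cutoffs are removed by a chain rule for transport in a
square integrable Maxwell field, which holds because massive particles are
slower than light.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

The Vlasov--Maxwell--Boltzmann system describes a dilute plasma whose particles
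collide and are accelerated by the electromagnetic field that they generate. In
its relativistic form it reads
\[
 \partial_tf+\hat p\cdot\nabla_xf+q(E+\hat p\times B)\cdot\nabla_pf=Q(f),
\]
where $\hat p$ is the velocity of a particle of momentum $p$, and $(E,B)$ solves
Maxwell's equations with the charge and current of $f$. Smooth solutions
conserve mass and energy and obey the $H$-theorem. These laws place $f$ in
$L\log L$ and the field in $L^2$.

Each half of the system has a large data theory. DiPerna and Lions constructed
renormalized solutions of the Boltzmann equation \cite{DL1} and weak solutions of
the Vlasov--Maxwell system \cite{DL2}; relativistic versions are in
\cite{DE,Rein}. The two theories do not combine directly. The collision term has
a meaning only in the equation for a nonlinear function $\beta(f)$. To recover
that equation after a weak limit one needs a chain rule for the transport
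operator, and the chain rule of \cite{DL3} requires a derivative of the force.
Electrostatic forces have this derivative, and Lions \cite{Lions} solved the
Vlasov--Poisson--Boltzmann system. With Maxwell's equations he obtained only
solutions involving a Young measure. Ars\'enio and Saint-Raymond \cite{ASR1}
constructed solutions with a defect measure for long-range interactions, where
collisions produce strong compactness. For cutoff kernels, and for hard spheres
in particular, their monograph \cite[Preface]{ASR2} records the existence of
renormalized solutions as an open problem. These works on the coupled system use
the Newtonian velocity, but the relativistic system presents the same obstacle.

Global solutions of the relativistic system are known near equilibrium \cite{GS}
and near vacuum \cite{CL}. Hu and Wang \cite{HW} discuss the weak stability and
large time behavior of renormalized solutions, with a section on the relativistic
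case; we do not use their results. The work closest to ours is that of Jabin and
Masmoudi \cite{JM}. Motivated by the same existence problem, they constructed an
almost everywhere flow for relativistic particles in an $L^2$ field that solves
Maxwell's equations in vacuum. For self-consistent fields, renormalization was
proved in \cite{BBN} under additional fractional regularity of both the density
and the field. The recent global regularity theorem \cite{OAI} concerns smooth
data without collisions.

In this paper we solve the existence problem for the relativistic system with
cutoff. We assume no smallness, symmetry or smoothness, and we show that the
Young measure of the approximating sequence is a Dirac mass. The Newtonian model,
in which particles may outrun light, is not covered. We make no claim of
uniqueness or of energy equality.

Our compactness scheme shares two features with the work of Constantin, Ignatova and Nguyen
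\cite{CIN} on the inviscid SQG equation. They smooth the advecting field by a
self-adjoint operator, so that the flow preserves measure and the Hamiltonian is
conserved exactly. They then pass to the limit in a quadratic term by splitting
the solution at amplitude $M$ and controlling the excess $(|f|-M)_+$ uniformly.
Collisions destroy the conservation of this excess, but the $H$-theorem still
bounds it. We use a similar splitting twice: to pass to the limit in the collision
operator, and to reduce the limit equation to bounded solutions, to which a chain
rule applies.

\subsection{The system and functional setting}

Let $\Om=\R^3$ or $\Om=\mathbb T^3$, and let $|x|$ be the distance to the origin.
There are $N$ species, with masses $m_a>0$ and charges $q_a\in\R$. The momentum
space $\cP$ is the disjoint union of $N$ copies of $\R^3$. Thus $m$ and $q$ are
functions on $\cP$, and $\int dp$ includes the sum over species. We put
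\[
 p^0=\sqrt{m^2+|p|^2},\qquad \hat p=p/p^0,\qquad w=p^0+|x|,\qquad
 \av f=\int f\dd p,
\]
\[
 \cT=\partial_t+\hat p\cdot\nabla_x,\qquad
 \cL=\cT+q(E+\hat p\times B)\cdot\nabla_p .
\]
The system is
\begin{gather}
 \cL f=Q(f),\qquad (\rho,j)=\int q\,(1,\hat p)f\dd p,\label{eq:vb}\\
 \partial_tE-\nabla\times B=-j,\quad \partial_tB+\nabla\times E=0,\quad
 \nabla\cdot E=\rho,\quad \nabla\cdot B=0.\label{eq:maxwell}
\end{gather}

Collisions are elastic. On quadruples $(p,p_*,p',p_*')$ in which $p'$ has the
species of $p$ and $p_*'$ has that of $p_*$, consider the Radon measure
\[
 d\Sigma=\delta(p^0+p_*^0-p'^0-p_*'^0)\,\delta(p+p_*-p'-p_*')\dd p\dd p_*\dd p'\dd p_*' .
\]
Its $(p,p_*)$-marginal has a locally bounded density. The transition rate is a
Borel function $W$ with values in $[0,\infty)$ such that
\begin{equation}\label{eq:symm}
 W(p,p_*,p',p_*')=W(p_*,p,p_*',p')=W(p',p_*',p,p_*).
\end{equation}
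Let $\cW=W\Sigma$, and let $A(p,p_*)$ be the density of the $(p,p_*)$-marginal of
$\cW$. With the usual abbreviations $f_*=f(p_*)$, $f'=f(p')$, $f_*'=f(p_*')$, we
have $Q=Q^+-Q^-$, where
\[
 \int\phi\,Q^+(f)\dd p=\int\phi(p)f'f_*'\dd\cW,\qquad
 Q^-(f)=f\,Af,\qquad Af=\int A(p,p_*)f_*\dd p_* .
\]
The entropy dissipation $D(f)\ge0$ is defined by
\[
 \int\phi\,D(f)\dd p=\frac14\int\phi(p)\,(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\dd\cW .
\]
We assume the relativistic form \cite{DE} of the cutoff condition of \cite{DL1}:
for every $R$,
\begin{equation}\label{eq:cutoff}
 a_R(p_*):=\int_{|p|\le R}A(p,p_*)\dd p\ \text{ is locally bounded, and }\
 \lim_{|p_*|\to\infty}\frac{a_R(p_*)}{p_*^0}=0 .
\end{equation}
A physical rate has the form $W=s\sigma/(p^0p_*^0p'^0p_*'^0)$, where $\sigma$ is
the differential cross-section and $s\le Cp^0p_*^0$ is the squared energy in the
center of momentum frame. Then $A\le2\sigma_{\rm tot}$. Hence \eqref{eq:cutoff}
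holds for hard spheres, and more generally if $\sigma_{\rm tot}\le Cs^\kappa$
with $\kappa<1$.

We write
\begin{gather*}
 \mathcal E=\iint p^0f\dd p\dd x+\frac12\int(|E|^2+|B|^2)\dd x,\qquad
 \mathcal H=\iint f\log f\dd p\dd x,\\
 \mathcal M=\iint f\,(1+w+|\log f|)\dd p\dd x+\int(|E|^2+|B|^2)\dd x .
\end{gather*}
The high amplitude cutoff modulus of \cite{CIN}, taken here in $L^1$, is
\begin{equation}\label{eq:tau}
 \tau_M(f)=\|(f-M)_+\|_{L^1(\Om\times\cP)},\qquad
 \tau_M(f)\le\frac{\mathcal M}{\log M}\quad(M>1).
\end{equation}

Local spaces in time always refer to $[0,\infty)$. We say that $\cL h=S$ with
datum $h_0$ if
\[
 \int_0^\infty\!\!\iint(h\,\cL\varphi+S\varphi)\dd p\dd x\dd t
 +\iint h_0\varphi(0)\dd p\dd x=0
\]
for all $\varphi\in C_c^\infty([0,\infty)\times\Om\times\cP)$. A function
$\beta\in C^1([0,\infty))$ is \emph{admissible} if $(1+r)\beta'(r)$ is bounded.
In that case $\beta(f)\in L^b_\loc$ for all $b<\infty$ whenever $f\in L^1_\loc$.

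\begin{definition}[Renormalized solution]
A triple $(f,E,B)$ with $0\le f\in C([0,\infty);L^1)$ and
$E,B\in C([0,\infty);L^2_{\rm w})$ is a renormalized solution if $\mathcal M(t)$
is locally bounded, $Q^\pm(f)/(1+f)\in L^1_\loc$, the equations
\eqref{eq:maxwell} hold in distributions, and
\begin{equation}\label{eq:renorm}
 \cL\beta(f)=\beta'(f)Q(f)\quad\text{with datum }\beta(f(0))
\end{equation}
for every admissible $\beta$.
\end{definition}

\subsection{Main theorems}

We assume \eqref{eq:symm} and \eqref{eq:cutoff} throughout.

\begin{theorem}[Global existence]\label{thm:main}
Let $f_0\ge0$, $E_0$, $B_0$ satisfy $\mathcal M(f_0,E_0,B_0)<\infty$,
$\nabla\cdot E_0=\av{qf_0}$ and $\nabla\cdot B_0=0$. Then
\eqref{eq:vb}--\eqref{eq:maxwell} has a global renormalized solution with these
initial data. The mass of each species is conserved, locally and globally, and
for every $t\ge0$,
\begin{equation}\label{eq:ineq}
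 \mathcal E(t)\le\mathcal E(0),\qquad
 \mathcal H(t)+\int_0^t\!\!\iint D(f)\dd p\dd x\dd t'\le\mathcal H(0).
\end{equation}
\end{theorem}

\begin{theorem}[Stability]\label{thm:stab}
Let $(f_n,E_n,B_n)$ be renormalized solutions such that, for every $T$,
\[
 \sup_n\Big[\sup_{t\le T}\mathcal M_n(t)
 +\int_0^T\!\!\iint D(f_n)\dd p\dd x\dd t\Big]<\infty .
\]
Then there is a renormalized solution $(f,E,B)$ such that, along a subsequence,
$f_n\rightharpoonup f$ in $L^1((0,T)\times\Om\times\cP)$ for every $T$,
$f_n(0)\rightharpoonup f(0)$ in $L^1$, and $(E_n,B_n)(t)\rightharpoonup(E,B)(t)$
in $L^2$ for every $t$. If $f_n(0)$ converges strongly in $L^1$, then $f_n\to f$
in $C([0,T];L^1)$ for every $T$.
\end{theorem}

\subsection{Main ideas and organization}

The weak limit of the bounded quantities $f_n/(1+\delta f_n)$ solves a linear
transport equation with a locally integrable source. As in Lions' treatment of
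the electrostatic case \cite{Lions}, we renormalize this equation and then let
the amplitude cutoff $1/\delta$ tend to infinity. The difficulty is to
renormalize at all, since the force is only in $L^2$.

For bounded momenta the symbol of $\cT$ does not vanish near the light cone. This
is the nonresonance used in \cite{BGP,JM}. Near the cone the force is therefore
the derivative, along free motion, of a function in $H^1$. Away from the cone the
wave operator is elliptic, and the field almost gains a derivative from its
sources. We compare two trajectories after subtracting the $H^1$ function from
their momenta. Every remaining error is then a product of two $L^2$ functions, or
loses only a logarithm.

Section~\ref{sec:collision} contains the cutoff estimates for the collision
operator. Section~\ref{sec:approx} constructs the approximate solutions. The
chain rule is proved in Section~\ref{sec:chain}, and both theorems in
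Section~\ref{sec:compact}. Appendix~\ref{app:average} supplies the averaging
lemma.

\section{High amplitude cutoffs and the collision operator}\label{sec:collision}

For $k>0$, let $W_k$ equal $W$ on the set where $W\le k$, all four momenta have
modulus at most $k$, and $|p-p'|\ge1/k$; let it vanish elsewhere. Since
$p-p'=p_*'-p_*$, the rate $W_k$ satisfies \eqref{eq:symm}. It increases to $W$
$\Sigma$-almost everywhere. We set $W_0=0$ and $W_\infty=W$, and we attach the
index $k$ to the associated objects.

\subsection{Estimates in the momentum variable}

\begin{lemma}\label{lem:basic}
For $k<\infty$ the kernel $A_k$ is bounded, and for $f,g\ge0$,
\begin{equation}\label{eq:Qk}
 \|Q_k^\pm(f)-Q_k^\pm(g)\|_{L^1_p}\le C_k\av{f+g}\|f-g\|_{L^1_p},\qquad
 \|Q_k^+(f)\|_{L^\infty_p}\le C_k\av f\|f\|_{L^\infty_p}.
\end{equation}
For $0\le k\le l\le\infty$, $k<\infty$ and $K>1$,
\begin{equation}\label{eq:arkeryd}
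 0\le Q_l^+(f)-Q_k^+(f)\le Kf\,(A-A_k)f+\frac{4D_l(f)}{\log K}.
\end{equation}
\end{lemma}

\begin{proof}
The $(p,p_*)$- and $(p',p_*')$-marginals of $\cW_k$ both have the bounded density
$A_k$. This gives the first estimate. For the second, it suffices to bound the
density of the $(p,p')$-marginal. With $y=p-p'$, this density is at most
\[
 k\int_{|p_*|\le k}\delta\big((p_*+y)^0-p_*^0-p^0+p'^0\big)\dd p_*,
 \qquad 1/k\le|y|\le2k .
\]
The energy is uniformly convex on bounded sets, so the derivative of
$(p_*+y)^0-p_*^0$ in the direction $y/|y|$ is at least $c_k|y|$. Integrating
first in that direction gives the bound. Finally, we integrate Arkeryd's
inequality $a\le Kb+(a-b)\log(a/b)/\log K$, with $a=f'f_*'$ and $b=ff_*$, against
$\cW_l-\cW_k$ to obtain \eqref{eq:arkeryd}.
\end{proof}

The compactness of the gain term was discovered by Lions \cite{Lions} and
extended to the relativistic operator by Andr\'easson \cite{And}. We need it for
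measurable rates and unequal masses. We prove it by a Fourier argument in the
spirit of \cite{BD}.

\begin{lemma}\label{lem:gain}
Let $k<\infty$. If $g_n\rightharpoonup^*g$ in $L^\infty(\cP)$, then
$Q_k^+(g_n)\to Q_k^+(g)$ in $L^1(\cP)$.
\end{lemma}

\begin{proof}
We treat one pair of species, with masses $m,m_*$. The functions
$G_n=g_n\otimes g_n-g\otimes g$ tend to zero weakly-$*$ in $L^\infty$. If $\phi_n$
is the sign of $Q_k^+(g_n)-Q_k^+(g)$, we must show that
\[
 \int G_n(p',p_*')\,\phi_n(p)\,W_k\dd\Sigma\longrightarrow0 .
\]
Passing to a subsequence, we may assume that $\phi_n\rightharpoonup^*\phi$. The
integral with $\phi$ in place of $\phi_n$ tends to zero. The rate $W_k$ can be
approximated in $L^1(\Sigma)$ by finite sums of products $a(p',p_*')b(p)$ with
$a,b\in C_c$. It is therefore enough to show that, for $\psi_n=b(\phi_n-\phi)$,
\[
 I_n(p',p_*')=\int\psi_n(p)\,
 \delta\Big(p^0+\sqrt{m_*^2+|P-p|^2}-P^0\Big)\dd p
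 \longrightarrow0\quad\text{in }L^1_\loc .
\]
Here $P=p'+p_*'$ and $P^0=p'^0+p_*'^0$. The functions $I_n$ are locally uniformly
bounded, so local convergence in measure suffices.

Put
\[
 s=(P^0)^2-|P|^2\ge(m+m_*)^2,\qquad u=\frac P{P^0},\qquad
 c=\frac{s+m^2-m_*^2}{2P^0}.
\]
Multiplying the argument of $\delta$ by the positive factor
$\sqrt{m_*^2+|P-p|^2}+P^0-p^0$ turns it into $2P^0(p^0-u\cdot p-c)$. Hence
\[
 I_n=\mathcal R\psi_n(u,c)-\frac1{P^0}\mathcal R(p^0\psi_n)(u,c),\qquad
 \mathcal R\psi(u,c)=\int\psi(p)\,\delta(p^0-u\cdot p-c)\dd p .
\]
The Fourier transform of $\mathcal R\psi_n$ in $c$ is
$\int\psi_n e^{-i\lambda p^0}e^{i\lambda u\cdot p}\dd p$. It is bounded and tends
to zero pointwise. By Plancherel's theorem in $u$, its squared $L^2_u$ norm is at
most $C|\lambda|^{-3}\|\psi_n\|_{L^2}^2$. Thus $\mathcal R\psi_n\to0$ in
$L^2(\{|u|<1\}\times\R)$, and the same holds for $\mathcal R(p^0\psi_n)$.

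The map $(p',p_*')\mapsto(P^0,P)$ is a submersion off the null set
$\hat p'=\hat p_*'$. At fixed $u$ we have
$\partial c/\partial P^0=(s-m^2+m_*^2)/(2(P^0)^2)>0$. Preimages of null sets under
$(p',p_*')\mapsto(u,c)$ are therefore null, and $I_n\to0$ locally in measure.
\end{proof}

\subsection{Removal of the amplitude cutoff}

\begin{proposition}\label{prop:collision}
Let $0\le f_n\rightharpoonup f$ in $L^1((0,T)\times\Om\times\cP)$. Assume that
\[
 \sup_{n,t}\iint p^0f_n\dd p\dd x<\infty,\qquad
 \omega(M):=\sup_{n,t}\tau_M(f_n(t))\longrightarrow0\quad(M\to\infty).
\]
Assume also that, for every $M$, $f_n\wedge M\rightharpoonup^*g^M$ and
$\av{\psi\,(f_n\wedge M)}\to\av{\psi g^M}$ in $L^1_\loc$ for all
$\psi\in C_c^\infty(\cP)$. Then:
\begin{itemize}
\item[(i)] $(A-A_k)f_n\to0$ in $L^1_\loc$ as $k\to\infty$, uniformly in $n$;
\item[(ii)] $Af_n\to Af$ in $L^1_\loc$;
\item[(iii)] $Q_k^+(f_n)\to Q_k^+(f)$ locally in measure, for each $k<\infty$.
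\end{itemize}
\end{proposition}

\begin{proof}
Let $b_k(p_*)=\int_{|p|\le R}(A-A_k)\dd p$. Then $0\le b_k\le a_R$ and $b_k\to0$
almost everywhere. We separate the region $|p_*|>R'$ and split $f_n$ at amplitude
$M$ in its complement. The integral of $(A-A_k)f_n$ over $|x|,|p|\le R$ and $t<T$
is then at most
\[
 C\sup_{|p_*|>R'}\frac{a_R}{p_*^0}+T\omega(M)\sup_{|p_*|\le R'}a_R
 +C_RTM\int_{|p_*|\le R'}b_k\dd p_* .
\]
Choosing $R'$, $M$ and $k$ in this order proves (i).

Fix $k$ and $M$. Every subsequence has a further subsequence along which
$(f_n\wedge M)(t,x,\cdot)\rightharpoonup^*g^M(t,x,\cdot)$ for almost every
$(t,x)$. By Lemma~\ref{lem:gain} and dominated convergence,
\[
 A_k(f_n\wedge M)\to A_kg^M,\qquad Q_k^+(f_n\wedge M)\to Q_k^+(g^M)
 \qquad\text{in }L^1_\loc .
\]
The function $f-g^M\ge0$ is the weak limit of $(f_n-M)_+$, so its $L^1$ norm is
at most $T\omega(M)$. Letting $M\to\infty$ gives $A_kf_n\to A_kf$ in $L^1_\loc$,
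and (ii) follows from (i). By \eqref{eq:Qk} and the Cauchy--Schwarz inequality,
\[
 \int_0^T\!\!\int\Big(\|Q_k^+(f_n)-Q_k^+(f_n\wedge M)\|_{L^1_p}^{1/2}
 +\|Q_k^+(f)-Q_k^+(g^M)\|_{L^1_p}^{1/2}\Big)\dd x\dd t\le C_{k,T}\,\omega(M)^{1/2}.
\]
This proves (iii).
\end{proof}

\section{Conservative approximation and uniform bounds}\label{sec:approx}

We smooth the force and the current with the same even mollifier $\zeta_\eps(x)$,
following the standard regularization of the Vlasov--Maxwell system
\cite{Rein}. The collision operator is normalized as in \cite{DL1}. For
$0<\eps<1$, let $\cL^\eps$ be the operator $\cL$ with the field
$\zeta_\eps*(E,B)$, and put
\[
 Q^\eps(f)=\frac{Q_{1/\eps}(f)}{1+\eps\av f},\qquad
 D^\eps(f)=\frac{D_{1/\eps}(f)}{1+\eps\av f},\qquad
 f_0^\eps=f_0\wedge\eps^{-1}+\eps e^{-w}.
\]
The approximate system is
\begin{equation}\label{eq:approx}
\begin{gathered}
 \cL^\eps f=Q^\eps(f),\qquad \partial_tE-\nabla\times B=-\zeta_\eps*j,\qquad
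 \partial_tB+\nabla\times E=0,\\
 (f,E,B)(0)=(f_0^\eps,E_0,B_0).
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:approx}
For data as in Theorem~\ref{thm:main}, the system \eqref{eq:approx} has a solution
on $[0,1/\eps]$ with $0<f\in C_tL^1\cap L^\infty$ and $E,B\in C_tL^2$. It satisfies
$\cL^\eps\beta(f)=\beta'(f)Q^\eps(f)$ for all $\beta\in C^1$, conserves the mass
of each species locally and globally, and obeys
\begin{equation}\label{eq:identities}
 \mathcal E(t)=\mathcal E(0),\qquad
 \mathcal H(t)+\int_0^t\!\!\iint D^\eps(f)=\mathcal H(0).
\end{equation}
Moreover, $\nabla\cdot B=0$, the distribution $\nabla\cdot E-\zeta_\eps*\rho$ is
independent of $t$ and tends to zero with $\eps$, and for $T\le1/\eps$,
\begin{equation}\label{eq:uniform}
 \sup_{t\le T}\mathcal M(t)+\int_0^T\!\!\iint D^\eps(f)\le C_T
\end{equation}
with $C_T$ independent of $\eps$.
\end{proposition}

\begin{proof}
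\emph{A given current.} Let $T_\eps=1/\eps$, and let $\mathcal K$ be the set of
$J\in L^2((0,T_\eps)\times\Om)$ with
\[
 \|J(t)\|_{L^2}\le\max|q|\,\|\zeta_\eps\|_{L^2}\|f_0^\eps\|_{L^1}
 \quad\text{for almost every }t.
\]
For $J\in\mathcal K$ we solve the two evolution equations for $(E,B)$ with current
$J$, using the unitary Maxwell group. The smoothed field and its spatial
derivatives are bounded uniformly on $\mathcal K$. The characteristics of
$\cL^\eps$ therefore form a measure-preserving flow, along which $w$ changes at a
bounded rate. We denote composition with this flow by $\sharp$.

By Lemma~\ref{lem:basic}, $Q^\eps$ is globally Lipschitz on the nonnegative cone
of $L^1$. Its loss part is at most $\lambda f$ for some $\lambda=\lambda(\eps)$.
Its gain part is bounded by $C_\eps$ times the norm of $f$, both in $L^\infty$ and
in $L^1(w\dd p\dd x)$. Picard iteration for
\[
 f^\sharp(t)=e^{-\lambda t}f_0^\eps
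 +\int_0^te^{-\lambda(t-t')}\big(Q^\eps(f)+\lambda f\big)^\sharp(t')\dd t'
\]
gives a unique nonnegative solution in $C([0,T_\eps];L^1)$. It satisfies
\begin{equation}\label{eq:twosided}
 c_\eps e^{-w}\le f\le C_\eps,\qquad \iint wf\dd p\dd x\le C_\eps,
\end{equation}
and it conserves mass. Hence $\zeta_\eps*j\in\mathcal K$.

\emph{The fixed point.} Suppose that $J_i\rightharpoonup J$ in $\mathcal K$. The
fields converge weakly at each time, so the smoothed fields converge pointwise,
and the flows converge locally uniformly. The corresponding isometries of $L^1$
converge strongly, uniformly in time. Duhamel's formula and Gronwall's lemma give
$f_i\to f$ in $C([0,T_\eps];L^1)$. Thus $J\mapsto\zeta_\eps*j$ is continuous on
the convex, weakly compact, metrizable set $\mathcal K$. The Schauder--Tychonoff
theorem provides a fixed point.

\emph{The identities.} The equation for $\beta(f)$ holds along the flow. By
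\eqref{eq:twosided} we have $|\log f|\le C_\eps(1+w)$, so the gain and loss terms
are integrable against $1$, $w$ and $\log f$. The symmetries \eqref{eq:symm} then
give the conservation of each species, the entropy identity, and
$\int p^0Q^\eps(f)\dd p=0$. Since $\zeta_\eps$ is even,
\[
 \frac d{dt}\iint p^0f=\int j\cdot(\zeta_\eps*E)=\int(\zeta_\eps*j)\cdot E
 =-\frac12\frac d{dt}\int(|E|^2+|B|^2).
\]
The statement about Gauss' law follows from $\partial_t\rho+\nabla\cdot j=0$ and
$f_0^\eps\to f_0$ in $L^1$. Since $|\hat p|<1$, we have
$\frac d{dt}\iint|x|f\le\iint f$. The initial mass, energy, moment and entropy
converge to those of the data by dominated convergence. Together with
\eqref{eq:identities} and the inequality
$f|\log f|\le f\log f+2wf+Ce^{-w/2}$, this proves \eqref{eq:uniform}.
\end{proof}

\section{The chain rule in a finite energy field}\label{sec:chain}

The result of this section is local and concerns one species at a time. We take
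$\Om=\R^3$, extending periodic functions when necessary, and write
$z=(x,p)\in\R^6$.

\begin{proposition}\label{prop:chain}
Let $E,B\in L^2_\loc$ solve \eqref{eq:maxwell} with $\rho,j\in L^1_\loc$ and with
initial values $E_0,B_0\in L^2_\loc$. Suppose that $h\in L^\infty_\loc$ solves
$\cL h=S\in L^1_\loc$ with datum $h_0\in L^\infty_\loc$. Then
$h\in C([0,\infty);L^1_\loc)$, $h(0)=h_0$, and for every $\beta\in C^1(\R)$,
\[
 \cL\beta(h)=\beta'(h)S\quad\text{with datum }\beta(h_0).
\]
\end{proposition}

We extend the field and its sources by zero to $t<0$. This adds the measures
$E_0\delta_{t=0}$ and $B_0\delta_{t=0}$ to the right sides of the evolution
equations in \eqref{eq:maxwell}. Differentiating once more, we find that the six
components $F_i\in L^2_\loc(\R^4)$ of $(E,B)$ satisfy
\begin{equation}\label{eq:wave}
 \Box F_i=\Div_{t,x}\mu_i,\qquad\Box=\partial_t^2-\Delta,
\end{equation}
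where the $\mu_i$ are vector-valued Radon measures. The force has the form
\begin{equation}\label{eq:force}
 F(t,x,p)=\sum_{i=1}^6F_i(t,x)\,\mathbf a_i(p)
\end{equation}
with smooth divergence-free fields $\mathbf a_i$. Only \eqref{eq:wave} and
\eqref{eq:force} are used below, and the $\mathbf a_i$ may be any such fields. We
fix Borel representatives of the $F_i$.

\subsection{Decomposition of the force}

\begin{lemma}\label{lem:decomp}
Fix $T,R$, and let $\mathcal O=[0,T]\times\{|x|\le R\}$. For each
$0<\delta<e^{-1}$ there are a smooth vector field $G(t,x,p)$ and functions
$\Gamma,U\ge0$ of $(t,x)$ with
\[
 \|\Gamma\|_{L^2(\mathcal O)}\le C,\qquad\|U\|_{L^1(\mathcal O)}\le C|\log\delta|,
\]
where $C$ is independent of $\delta$, such that the following holds. Put
$H=F-\cT G$, and let subscripts $1,2$ denote evaluation at
$(t,x_1),(t,x_2)\in\mathcal O$. Then, at any common momentum $|p|\le R$,
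\begin{align}
 |F|+|\nabla_pF|+|\nabla_xG|&\le\Gamma,\label{eq:dec1}\\
 |G_1-G_2|+|\nabla_pG_1-\nabla_pG_2|&\le(\Gamma_1+\Gamma_2)|x_1-x_2|,\label{eq:dec2}\\
 |H_1-H_2|&\le(U_1+U_2)(|x_1-x_2|+\delta).\label{eq:dec3}
\end{align}
\end{lemma}

\begin{proof}
It suffices to treat one term $F_i\mathbf a_i$. Let $\theta\in C_c^\infty(\R^4)$
equal $1$ on $\mathcal O$. Let $\Phi$ be a mollification of $\theta F_i$ at a
scale at most $1$, so fine that $\|\Phi-\theta F_i\|_{L^1}\le\delta$. By
\eqref{eq:wave},
\[
 \Box\Phi=\Div_{t,x}\mu+\mu_0,\qquad
 \|\Phi\|_{L^2}+\|\mu\|_{L^1}+\|\mu_0\|_{L^1}\le C,
\]
where all three functions are smooth and supported in a fixed compact set.

Choose $\kappa<\kappa'<\kappa''<1$ with $|\hat p|\le\kappa$ for $|p|\le R+1$. Let
$\chi(\tau,\xi)$ be even, homogeneous of degree zero and smooth off the origin,
with $\chi=1$ for $|\tau|\le\kappa'|\xi|$ and $\chi=0$ for
$|\tau|\ge\kappa''|\xi|$. Using the Fourier transform in $(t,x)$, define
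\[
 \widehat{\Phi^{\rm e}}=\chi\widehat\Phi,\qquad
 \widehat G=\frac{(1-\chi)\widehat\Phi}{i(\tau+\hat p\cdot\xi)}\,\mathbf a_i(p).
\]
Then $G$ is smooth, and on $\mathcal O$,
\[
 H=\big(\Phi^{\rm e}+(\theta F_i-\Phi)\big)\mathbf a_i .
\]

On the support of $1-\chi$ we have $|\tau+\hat p\cdot\xi|\ge c(|\tau|+|\xi|)$.
Hence $\nabla_x\nabla_p^lG(\cdot,p)$ is bounded in $L^2(\R^4)$ for $l\le3$,
uniformly for $|p|\le R+1$. By Sobolev's inequality in $p$, the function
\[
 \Gamma^0=\sup_{|p|\le R}\big(|\nabla_xG|+|\nabla_x\nabla_pG|\big)
\]
is bounded in $L^2(\R^4)$. Let $\mathsf M$ be the Hardy--Littlewood maximal
operator in $x$. The standard inequality
\[
 |g(x_1)-g(x_2)|\le C|x_1-x_2|
 \big(\mathsf M|\nabla g|(x_1)+\mathsf M|\nabla g|(x_2)\big),\qquad g\in C^1,
\]
gives \eqref{eq:dec1} and \eqref{eq:dec2} with
$\Gamma=C(|\theta F_i|+\Gamma^0+\mathsf M\Gamma^0)$.

The symbol $\chi/(|\xi|^2-\tau^2)$ is smooth off the origin and homogeneous of
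degree $-2$. Its kernel $K_0$ on $\R^4$ has the same two properties, and
\[
 \Phi^{\rm e}=\nabla K_0*\mu+K_0*\mu_0 .
\]
On a fixed ball, both $K=K_0$ and $K=\nabla K_0$ satisfy $|K(Y)|\le C|Y|^{-3}$ and
$|\nabla K(Y)|\le C|Y|^{-4}$. Consequently,
\[
 |K(Y_1)-K(Y_2)|\le C(|Y_1-Y_2|+\delta)\big(k_\delta(Y_1)+k_\delta(Y_2)\big),
 \qquad k_\delta(Y)=\frac1{|Y|^3(|Y|+\delta)} .
\]
To see this, suppose that $|Y_1|\le|Y_2|$ and put $d=|Y_1-Y_2|$. If
$d\le|Y_1|/2$, use the gradient bound and $d/|Y_1|\le(d+\delta)/(|Y_1|+\delta)$.
Otherwise use the size bound and $(d+\delta)/(|Y_1|+\delta)\ge1/2$. The integral
of $k_\delta$ over a fixed ball of $\R^4$ is at most $C|\log\delta|$. Thus
\eqref{eq:dec3} holds with
\[
 U=C\,k_\delta*(|\mu|+|\mu_0|)+C\delta^{-1}|\theta F_i-\Phi| .\qedhere
\]
\end{proof}

\subsection{The two-point estimate}

We use the logarithmic distance of Crippa and De Lellis \cite{CDL}, with
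different weights on position and momentum as in \cite{BBC}.

\begin{lemma}\label{lem:unique}
Let $\mathbb P$ be a finite measure on $C([0,T];\R^6)$, concentrated on integral
curves $\gamma=(X,P)$ of $(\hat p,F)$ with $|X|,|P|\le R$. Assume that its time
marginals are at most $C\dd z$. Then for every $t_0\in[0,T]$ there is a Borel map
$Z_{t_0}$ such that $\gamma=Z_{t_0}(\gamma(t_0))$ for $\mathbb P$-almost every
$\gamma$.
\end{lemma}

\begin{proof}
We disintegrate $\mathbb P=\int\mathbb P_z\dd\lambda(z)$ according to the value
$z=\gamma(t_0)$, and set $\pi=\int\mathbb P_z\otimes\mathbb P_z\dd\lambda(z)$.
Both marginals of $\pi$ equal $\mathbb P$. It suffices to prove that
$\gamma_1=\gamma_2$ for $\pi$-almost every pair, since the measures $\mathbb P_z$
are then Dirac masses.

Take $G,H,\Gamma,U$ from Lemma~\ref{lem:decomp}. Omitting $t$ from the notation,
we define the corrected momentum difference
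\[
 J=P_1-P_2-\big[G(X_1,P_2)-G(X_2,P_2)\big].
\]
Both values of $G$ are taken at the same momentum. Differentiation gives
\begin{align*}
 \dot J={}&\big[F(X_1,P_1)-F(X_1,P_2)\big]+\big[H(X_1,P_2)-H(X_2,P_2)\big]\\
 &-(\hat P_1-\hat P_2)\cdot\nabla_xG(X_1,P_2)
 -F(X_2,P_2)\cdot\big[\nabla_pG(X_1,P_2)-\nabla_pG(X_2,P_2)\big].
\end{align*}
Write $\bar\Gamma=\Gamma(t,X_1)+\Gamma(t,X_2)$, and define $\bar U$ in the same
way. By \eqref{eq:dec1}--\eqref{eq:dec3},
\begin{align*}
 |P_1-P_2|&\le|J|+\bar\Gamma|X_1-X_2|,\\
 |\dot J|&\le C\bar\Gamma|P_1-P_2|+C\bar\Gamma^2|X_1-X_2|
 +\bar U(|X_1-X_2|+\delta).
\end{align*}
Also $|\dot X_1-\dot X_2|\le|P_1-P_2|/m$. For $0<\alpha\le1$, the quantity
\[
 \Theta=|X_1-X_2|+\alpha|J|+\delta
\]
therefore satisfies $\Theta(t_0)=\delta$ and
\[
 |\dot\Theta|\le C\big(\alpha^{-1}+\bar\Gamma+\alpha\bar\Gamma^2+\alpha\bar U\big)\Theta .
\]
The laws of $X_1(t)$ and $X_2(t)$ have bounded densities, because the momenta are
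bounded. Integrating, and choosing $\alpha=|\log\delta|^{-1/2}$, we obtain
\[
 \int\sup_{t\le T}\log\frac{\Theta(t)}\delta\dd\pi
 \le C\big(\alpha^{-1}+1+\alpha|\log\delta|\big)\le C|\log\delta|^{1/2}.
\]
Hence, for $\eta>\delta$,
\[
 \pi\Big\{\sup_{t\le T}|X_1-X_2|>\eta\Big\}
 \le\frac{C|\log\delta|^{1/2}}{\log(\eta/\delta)} .
\]
Letting $\delta\to0$ shows that $X_1=X_2$ almost surely. Then
$\hat P_1=\hat P_2$, and so $P_1=P_2$.
\end{proof}

\subsection{Equations with a source}

We use Ambrosio's superposition principle \cite{AC} in the following form. Let
$(u_t)_{0\le t\le T}$ be a narrowly continuous family of finite nonnegative
measures on $\R^d$ that solves $\partial_tu+\Div(bu)=0$, with
$\int_0^T\!\int|b|\dd u_t\dd t<\infty$. Then there is a finite measure on
$C([0,T];\R^d)$, concentrated on absolutely continuous integral curves of $b$,
whose marginal at each time $t$ is $u_t$. To apply it, we turn the source into a
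flux in an additional variable.

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Fix $T$. If $\psi\in C_c^\infty(\R^6)$, then
$\cL(\psi h)=\psi S+h\cL\psi\in L^1((0,T)\times\R^6)$. Since the assertion is
local, we may assume that $h$, $h_0$ and $S$ are supported in $|x|,|p|\le R$. We
take the weakly-$*$ continuous representative of $h$, for which $h(0)=h_0$. Each
$\mathbf a_i$ is a curl. By cutting off its potential outside $|p|\le R+1$, we
make it divergence-free and supported in $|p|<R_1$, for some $R_1>R+T$. This does
not change the equation for $h$. Put $b=(\hat p,F)$.

We first construct a background solution. Mollify the $F_i$, transport the
indicator of $\{|x|,|p|\le R_1\}$ by the resulting smooth flow, and take a
weak-$*$ limit. Since $|\hat p|<1$ and the ball $|p|\le R_1$ is invariant, we
obtain a compactly supported solution of $\cL\varpi=0$ on $[0,T]$ with
$0\le\varpi\le1$ and $\varpi=1$ for $|x|,|p|\le R$. We take it weakly-$*$
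continuous in time.

Choose $\Psi\in C_c^\infty(0,1)$ with $\int\Psi=1$, and $c>0$ with
$c\|h\|_{L^\infty}\|\Psi'\|_{L^\infty}\le1/2$. On $\R^6_z\times\R_y$ set
\[
 u=\varpi(t,z)\one_{(0,1)}(y)+c\,h(t,z)\Psi'(y),\qquad
 V=-\frac{c\,S(t,z)\Psi(y)}u,
\]
with $V=0$ where $S\Psi=0$. Then $u\ge0$, we have $u\ge1/2$ where $S\Psi\ne0$, and
\[
 \partial_tu+\Div_z(bu)+\partial_y(Vu)=0 .
\]
The superposition principle gives a measure $\widetilde{\mathbb P}$ on curves
$(\gamma,y)$. The law $\mathbb P$ of $\gamma$ has time marginals $\varpi(t)\dd z$,
so Lemma~\ref{lem:unique} applies to it.

Let $\Xi$ be a bounded Borel function of $\gamma$. At each fixed time,
$\Xi(\gamma)=\Xi(Z_t(\gamma(t)))$ is a function of $\gamma(t)$ alone. We may
therefore compute with the marginal $u(t)$. Using $\int y\Psi'\dd y=-1$,
$\varpi h=h$ and $\varpi S=S$, we find
\begin{align*}
 \int\Xi(\gamma)\,y(t)\dd\widetilde{\mathbb P}
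 &=\int\Xi(\gamma)\big[\tfrac12-c\,h(t,\gamma(t))\big]\dd\mathbb P
 &&\text{for every }t,\\
 \int\Xi(\gamma)\,\dot y(t)\dd\widetilde{\mathbb P}
 &=-c\int\Xi(\gamma)\,S(t,\gamma(t))\dd\mathbb P
 &&\text{for almost every }t .
\end{align*}
Since $\Xi$ is arbitrary, it follows that for every $t$,
\begin{equation}\label{eq:duhamel}
 h(t,\gamma(t))=h_0(\gamma(0))+\int_0^tS(t',\gamma(t'))\dd t'
 \qquad\mathbb P\text{-almost everywhere}.
\end{equation}
The right side is absolutely continuous in $t$.

We may assume that $\beta(0)=0$. For smooth $\varphi$ we then have
\[
 \int\beta(h(t))\varphi(t)\dd z
 =\int\beta(h(t,\gamma(t)))\,\varphi(t,\gamma(t))\dd\mathbb P .
\]
We insert \eqref{eq:duhamel} and apply the one-dimensional chain rule on each
curve. This gives, for every $t$,
\[
 \int\beta(h(t))\varphi(t)\dd z=\int\beta(h_0)\varphi(0)\dd z
 +\int_0^t\!\!\int\big(\beta(h)\cL\varphi+\beta'(h)S\varphi\big)\dd z\dd t',
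\]
which is the asserted equation. The choice $\beta(r)=r^2$, $\varphi=1$ shows that
$\|h(t)\|_{L^2}$ is continuous. Weak continuity then implies strong continuity.
\end{proof}

\section{Compactness and proofs of the main theorems}\label{sec:compact}

We treat the two theorems together. Let $(f_n,E_n,B_n)$ be either the solutions of
Proposition~\ref{prop:approx} with $\eps_n\to0$, or the sequence in
Theorem~\ref{thm:stab}. In the second case we put $\eps_n=0$ and do not smooth the
field. We write $\cL_n$ for the transport operator, and set
\[
 l_n=1/\eps_n,\qquad\lambda_n=(1+\eps_n\av{f_n})^{-1},\qquad
 D_n=\lambda_nD_{l_n}(f_n).
\]
Then $\lambda_n\to1$ in measure. For admissible $\beta$,
\begin{equation}\label{eq:n}
 \cL_n\beta(f_n)=\lambda_n\beta'(f_n)\big(Q_{l_n}^+(f_n)-f_nA_{l_n}f_n\big).
\end{equation}
On every interval $[0,T]$, the quantities $\mathcal M_n(t)$ and $\|D_n\|_{L^1}$
are bounded. In particular, by \eqref{eq:tau},
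\begin{equation}\label{eq:tail}
 \sup_n\sup_{t\le T}\tau_M(f_n(t))\le\frac{C_T}{\log M}.
\end{equation}
We pass to subsequences without relabeling, diagonally in $T$.

\subsection{Weak limits and averages}

The bound \eqref{eq:tail} gives uniform integrability, and the moment of $w$ gives
tightness. Hence $f_n\rightharpoonup f$ and $f_n(0)\rightharpoonup f_0$ in $L^1$.
Let $\nu_{t,x,p}$ and $\nu^0_{x,p}$ be the Young measures of these sequences. For
continuous $\beta$ of at most linear growth, the weak limits of $\beta(f_n)$ and
$\beta(f_n(0))$ are
\[
 \overline\beta=\int\beta(r)\dd\nu(r),\qquad
 \overline\beta^{\,0}=\int\beta(r)\dd\nu^0(r).
\]
The fields are bounded in $L^\infty_tL^2_x$ and equicontinuous in time as
distributions. They converge weakly at every time to a weakly continuous pair
$(E,B)$. The linear equations \eqref{eq:maxwell} pass to the limit, and the
smoothed fields have the same weak limit. By convexity, and by the elementary
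bound on $f|\log f|$ used in Section~\ref{sec:approx}, $\mathcal M(f,E,B)$ is
essentially bounded on $[0,T]$.

By \eqref{eq:arkeryd} with $k=0$, for every $K\ge2$,
\begin{equation}\label{eq:dominate}
 \lambda_n|\beta'(f_n)|\big(Q_{l_n}^+(f_n)+f_nA_{l_n}f_n\big)
 \le C_\beta\Big(K\,Af_n+\frac{D_n}{\log K}\Big).
\end{equation}
Since $a_R\le C_Rp_*^0$, the right side is bounded in $L^1_\loc$. For bounded
admissible $\beta$, Lemma~\ref{lem:average} now applies to \eqref{eq:n} and yields
\begin{equation}\label{eq:averages}
 \av{\psi\beta(f_n)}\longrightarrow\av{\psi\overline\beta}
 \quad\text{in }L^1_\loc,\qquad\psi\in C_c^\infty(\cP).
\end{equation}
This extends to every Lipschitz $\beta$. Indeed, $\beta(r\wedge M)$ is a uniform
limit of bounded admissible functions, and
$|\beta(r)-\beta(r\wedge M)|\le C(r-M)_+$ is controlled by \eqref{eq:tail}. All
the hypotheses of Proposition~\ref{prop:collision} are thus satisfied. In
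particular $Af_n\to Af$ in $L^1_\loc$. Taking $K$ large then shows that the left
side of \eqref{eq:dominate} is locally uniformly integrable.

\subsection{The equation for the Young measure}

\begin{lemma}\label{lem:young}
If $\beta$ is admissible and nondecreasing, then
$\overline{\beta'}\,Q^+(f)\in L^1_\loc$ and
\begin{equation}\label{eq:young}
 \cL\overline\beta=\overline{\beta'}\,Q^+(f)-\overline{r\beta'}\,Af
 \quad\text{with datum }\overline\beta^{\,0}.
\end{equation}
\end{lemma}

\begin{proof}
We test \eqref{eq:n} with products $\varphi(t,x)\psi(p)$, whose span is dense. The
averages in \eqref{eq:averages} are bounded in $L^3_\loc$, so they converge in
$L^2_\loc$. By \eqref{eq:force}, the force term is a sum of products of such
averages with weakly convergent fields, and it passes to the limit.

By Proposition~\ref{prop:collision}, $\lambda_nA_{l_n}f_n\to Af$ in $L^1_\loc$,
while $f_n\beta'(f_n)$ is bounded. The loss term therefore converges weakly to
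$\overline{r\beta'}\,Af$.

Fix $k<\infty$. The sequence $\lambda_n\beta'(f_n)Q_k^+(f_n)$ is locally uniformly
integrable by \eqref{eq:dominate}, and $\lambda_nQ_k^+(f_n)\to Q_k^+(f)$ locally
in measure. By Egorov's theorem, the weak limit of the first sequence is
$\overline{\beta'}\,Q_k^+(f)$. For $l_n\ge k$, the inequality \eqref{eq:arkeryd}
gives
\[
 0\le\lambda_n\beta'(f_n)\big(Q_{l_n}^+-Q_k^+\big)(f_n)
 \le C_\beta\Big(K(A-A_k)f_n+\frac{D_n}{\log K}\Big).
\]
By Proposition~\ref{prop:collision}(i), the right side is small in $L^1_\loc$,
uniformly in $n$, if we choose first $K$ and then $k$ large. Since
$Q_k^+(f)\uparrow Q^+(f)$, the weak limit of the gain term is
$\overline{\beta'}\,Q^+(f)$.
\end{proof}

\subsection{Renormalization of the limit}

Apply Lemma~\ref{lem:young} to $\ell(r)=\log(1+r)$. By Jensen's inequality,
\begin{equation}\label{eq:gainint}
 \frac{Q^+(f)}{1+f}\le\overline{\ell'}\,Q^+(f)\in L^1_\loc .
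\end{equation}
Also $Q^-(f)/(1+f)\le Af\in L^1_\loc$.

Now let $\beta_\delta(r)=r/(1+\delta r)$, a smooth cutoff at amplitude $1/\delta$,
and put $g_\delta=\overline{\beta_\delta}$. The function $g_\delta$ is bounded and
solves \eqref{eq:young}, whose right side is locally integrable.
Proposition~\ref{prop:chain} gives, for every admissible $\beta$,
\begin{equation}\label{eq:delta}
 \cL\beta(g_\delta)=\beta'(g_\delta)
 \Big(\overline{\beta_\delta'}\,Q^+(f)-\overline{r\beta_\delta'}\,Af\Big)
 \quad\text{with datum }\beta\big(\overline{\beta_\delta}^{\,0}\big).
\end{equation}
We dominate the right side uniformly in $\delta$. First,
$r\beta_\delta'\le\beta_\delta$. Next,
$\beta_\delta'\le\ell'\,(1+\beta_\delta)$, where $\ell'$ decreases and
$1+\beta_\delta$ increases. Chebyshev's correlation inequality for the probability
measure $\nu$ therefore gives
\[
 \overline{r\beta_\delta'}\le g_\delta,\qquad
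 \overline{\beta_\delta'}\le\overline{\ell'}\,(1+g_\delta).
\]
Since $|\beta'(g_\delta)|\le C/(1+g_\delta)$, the right side of \eqref{eq:delta}
is bounded in modulus by $C(\overline{\ell'}\,Q^+(f)+Af)$, which is locally
integrable by \eqref{eq:gainint}.

As $\delta\downarrow0$, monotone convergence gives
\[
 g_\delta\uparrow f,\qquad\overline{r\beta_\delta'}\uparrow f,\qquad
 \overline{\beta_\delta'}\uparrow1,\qquad\overline{\beta_\delta}^{\,0}\uparrow f_0
\]
almost everywhere. Moreover $|\beta(g_\delta)|\le C(1+\sqrt f)$, so
$\beta(g_\delta)\to\beta(f)$ in $L^2_\loc$. Passing to the limit in
\eqref{eq:delta} proves \eqref{eq:renorm}, with datum $\beta(f_0)$.

Proposition~\ref{prop:chain}, applied to $h=\beta_1(f)$, shows that $\beta_1(f)$
is continuous in time with values in $L^1_\loc$. By Fatou's lemma the bound on
$\mathcal M$ holds at every time. It provides uniform integrability and tightness,
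so $f\in C([0,\infty);L^1)$ and $f(0)=f_0$. Thus $(f,E,B)$ is a renormalized
solution.

\subsection{Strong convergence}

Assume now that $f_n(0)\to f_0$ strongly, so that $\nu^0=\delta_{f_0}$. As in
\cite{Lions}, consider the concavity defect
\[
 d=\ell(f)-\overline\ell,\qquad0\le d\le\min(f,\sqrt f).
\]
We subtract \eqref{eq:young} from \eqref{eq:renorm}, both with $\beta=\ell$. Since
$r\ell'=1-\ell'$ and $\ell'$ is convex,
\[
 \cL d=-\big(\overline{\ell'}-\ell'(f)\big)\big(Q^+(f)+Af\big)\le0
 \quad\text{with datum }0 .
\]
Let $\theta\in C_c^\infty(\{|y|<2\})$ satisfy $0\le\theta\le1$ and $\theta=1$ on
the unit ball. We test with $\theta_R=\theta(x/R)\theta(p/R)$, omitting the first
factor on the torus. For almost every $t\le T$,
\begin{align*}
 \iint d(t)\,\theta_R
 &\le\frac CR\int_0^T\!\!\iint f
 +\frac CR\int_0^T\!\!\iint_{R\le|p|\le2R}(|E|+|B|)\sqrt f\\
 &\le\frac{C_T}R+C\|(E,B)\|_{L^2((0,T)\times\Om)}
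 \Big(\int_0^T\!\!\iint_{|p|\ge R}p^0f\Big)^{1/2}.
\end{align*}
The second line follows from the Cauchy--Schwarz inequality, because the momentum
shell has volume $CR^3$ and $p^0\ge R$ on it. The right side tends to zero as
$R\to\infty$, so $d=0$. Strict concavity of $\ell$ forces $\nu=\delta_f$. Hence
$f_n\to f$ locally in measure, and therefore in $L^1((0,T)\times\Om\times\cP)$.

It remains to make the convergence uniform in time. By \eqref{eq:n} and the
uniform integrability in \eqref{eq:dominate}, the pairings of $\beta_1(f_n)$ and
$\beta_1(f_n)^2$ with a fixed test function are equicontinuous in $t$. They
therefore converge uniformly to those of $\beta_1(f)$ and $\beta_1(f)^2$. If
$t_n\to t$, it follows that $\beta_1(f_n(t_n))\to\beta_1(f(t))$ in $L^2_\loc$. By
\eqref{eq:tail} and tightness, $f_n(t_n)\to f(t)$ in $L^1$. This proves
convergence in $C([0,T];L^1)$ and completes the proof of Theorem~\ref{thm:stab}.

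\subsection{The energy and entropy inequalities}

For the approximate solutions we have $f_0^{\eps_n}\to f_0$ in $L^1$. The limit is
thus a renormalized solution with the prescribed data, and $f_n\to f$ in
$C([0,T];L^1)$. The conservation of each species passes to the limit. The energy
inequality follows from \eqref{eq:identities}, Fatou's lemma, and the weak
convergence of the fields at every time.

For the entropy, we apply Fatou's lemma to the nonnegative functions
\[
 f_n\log f_n+\sqrt w\,f_n+Ce^{-\sqrt w/2}.
\]
The integrals of $\sqrt w\,f_n(t)$ converge, because those of $wf_n(t)$ are
bounded. Hence $\mathcal H(t)\le\liminf\mathcal H_n(t)$. Finally, the one-particle
marginals of $\cW$ are absolutely continuous. Along a subsequence, all four
values of $f_n$ in the dissipation therefore converge
$dt\dd x\dd\cW$-almost everywhere. The function $(a-b)\log(a/b)$, set equal to $0$
when $a=b$, is lower semicontinuous on $[0,\infty)^2$. Fatou's lemma gives
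\[
 \int_0^t\!\!\iint D(f)\le\liminf_{n\to\infty}\int_0^t\!\!\iint D_n .
\]
With \eqref{eq:identities}, this yields \eqref{eq:ineq} and proves
Theorem~\ref{thm:main}.

\appendix

\section{The averaging lemma}\label{app:average}

The following statement is a version of the results of \cite{DL2,DLM}. We include
a short proof.

\begin{lemma}\label{lem:average}
Let $h_n$ be bounded in $L^\infty_\loc$, and suppose that
$\cT h_n=S_n+\Div_pV_n$ for $t>0$, with $S_n$ and $V_n$ bounded in $L^1_\loc$.
Then, for every $\psi\in C_c^\infty(\cP)$, the sequence $\av{\psi h_n}$ is
relatively compact in $L^1_\loc$.
\end{lemma}

\begin{proof}
After multiplication by a cutoff, we may assume that all the functions are
supported in a fixed compact subset of $\R^7$. We drop the index $n$. Let
$P_\Lambda$ be the Littlewood--Paley projection in $(t,x)$ at dyadic frequency
$\Lambda\ge1$. For $1\le\lambda\le\Lambda$ put
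\[
 R_\lambda g=(\lambda+\cT)^{-1}g
 =\int_0^\infty e^{-\lambda r}g(t-r,x-r\hat p,p)\dd r,
\]
so that $h=\lambda R_\lambda h+R_\lambda S+R_\lambda\Div_pV$. The map
$p\mapsto\hat p$ is a diffeomorphism onto the unit ball. Hence, for
$|(\tau,\xi)|\simeq\Lambda$,
\[
 \int\frac{\lambda^2|\psi|^2\dd p}{\lambda^2+(\tau+\hat p\cdot\xi)^2}
 \le\frac{C\lambda}\Lambda .
\]
By Plancherel's theorem,
$\|P_\Lambda\av{\psi\lambda R_\lambda h}\|_{L^2}\le C(\lambda/\Lambda)^{1/2}$. The
second term contributes at most $C/\lambda$ in $L^1$. For the third we use
\[
 R_\lambda\Div_pV=\Div_pR_\lambda V
 +\sum_i\int_0^\infty re^{-\lambda r}
 \big((\partial_{p_i}\hat p)\cdot\nabla_xV_i\big)(t-r,x-r\hat p,p)\dd r .
\]
Integration by parts in $p$ and Bernstein's inequality bound its contribution by
$C(\lambda^{-1}+\Lambda\lambda^{-2})$ in $L^1$. With $\lambda=\Lambda^{2/3}$, the
$L^1$ norm of $P_\Lambda\av{\psi h}$ on a compact set is at most
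$C\Lambda^{-1/6}$. This is summable over dyadic $\Lambda$, and compactness
follows.
\end{proof}

\end{document}
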